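\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Homeo}{{\rm Homeo}\,(M)}
\newcommand{\Prob}{{\rm Prob}}
\newcommand{\F}{{\rm F}}
\newcommand{\graph}{{\mathcal G}}

\begin{document}

\title[Amenable actions of free groups on manifolds]{Generic amenability and minimal amenable actions for free groups on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected smooth manifold. We prove that an open and dense set of $r$-tuples of homeomorphisms of $M$ defines a topologically amenable action of the free group of rank $r$. In particular, all point stabilizers are cyclic on this set. A similar theorem holds for free products of two amenable groups of diffeomorphisms whose topological conjugacy classes are prescribed. As an application, every closed connected smooth manifold carries a minimal amenable action of a non-abelian free group.
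\end{abstract}

\maketitle

\noindent {\small Key-words: free groups - amenable actions - generic homeomorphisms - cyclic stabilizers}

\smallskip

\noindent {\small AMS-Classification: 37B05 - 37C85 - 57S05 - 46L55}

\section{Introduction}

We solve two problems about actions of free groups on closed manifolds, and we start by describing them. Both involve the following notion. An action of a countable group $G$ on a compact space $X$ is (topologically) {\it amenable}\, if, for every finite set $A\subset G$ and every $\varepsilon>0$, there is a continuous map $x\mapsto m_x$ from $X$ to the set $\Prob(G)\subset\ell^1(G)$ of probability measures on $G$ such that
\begin{equation}\label{amenable}
\max_{g\in A}\ \sup_{x\in X}\ \Vert g\cdot m_x-m_{gx}\Vert_1<\varepsilon .
\end{equation}
This is the topological form of Zimmer's notion, see \cite{ADR}, \cite{BO}. The model is the action of a free group on the ends of its Cayley tree.

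The first problem is whether a typical action of a free group on a closed manifold is amenable. It is well known that generic homeomorphisms generate a free group, see \cite{Ghys} for the circle and \cite{Mann} for other manifolds. Akhmedov and Cohen \cite{AC} used the ping-pong lemma to obtain free discrete groups which persist under perturbation. These arguments follow a single orbit, or take place inside one ball, whereas amenability constrains all orbits at once. For actions on the Cantor set there is an easy way to gain amenability: multiply by the action on the ends of the tree, which yields a Cantor set again. On a manifold the space cannot be enlarged in this way.

The second problem is to decide which closed manifolds carry a {\it minimal}\, amenable action of a non-amenable group. Such actions matter for the classification of $C^*$-algebras. Gardella, Geffen, Kranz and Naryshkin \cite{GGKN} proved that the crossed product of any minimal, amenable and topologically free action of a non-abelian free group on a compact metric space is a Kirchberg algebra satisfying the Universal Coefficient Theorem (UCT). The classical examples on manifolds are boundary actions: lattices acting on full flag manifolds, and hyperbolic groups whose boundary is a sphere \cite{Adams}. Suzuki \cite{Suzuki} obtained further examples on products $Z\times Y$, as skew products over a minimal amenable action on $Z$. All the constructions known to us require a manifold of such a special form.

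Throughout the paper, $M$ is a closed connected smooth manifold of dimension $n\geq1$, with a Riemannian distance $d$. The group $\Homeo$ carries the topology of uniform convergence, for which it is a Polish group. Diffeomorphisms are $C^\infty$. We write $\F_r$ for the free group of rank $r\geq2$, and we identify $\Homeo^r$ with the space of actions of $\F_r$ on $M$.

\medskip

\noindent {\bf Theorem A}. {\sl There is an open and dense set $\mathcal U\subset\Homeo^r$ such that every action of $\F_r$ belonging to $\mathcal U$ has the following properties.
\begin{enumerate}
\item It is amenable.
\item Every subgroup of $\F_r$ which preserves a probability measure on $M$ is trivial or cyclic. In particular, this holds for the stabilizer of every point.
\end{enumerate}
The set $\mathcal U$ contains actions by diffeomorphisms.}

\medskip

The usual consequences of amenability therefore hold on $\mathcal U$. For instance, for {\it every}\, quasi-invariant measure, the orbit equivalence relation is hyperfinite almost everywhere \cite{CFW} and the Koopman representation is weakly contained in the regular one \cite{Kuhn}.

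To reach minimal actions, we keep the dynamics of the generators fixed and vary only their relative position. Given subgroups $\Gamma_1,\Gamma_2$ of $\Homeo$ and $h\in\Homeo$, let $\rho_h$ be the action of the free product $\Gamma_1\ast\Gamma_2$ defined by
$$
\rho_h(\gamma)=\gamma\quad(\gamma\in\Gamma_1),\qquad \rho_h(\beta)=h^{-1}\beta h\quad(\beta\in\Gamma_2).
$$

\medskip

\noindent {\bf Theorem B}. {\sl Let $\Gamma_1,\Gamma_2$ be non-trivial countable amenable groups of diffeomorphisms of $M$. Assume that their elements, apart from the identity, have finitely many fixed points. Then there is a dense $G_\delta$ set $\mathcal V\subset\Homeo$ such that, for every $h\in\mathcal V$:
\begin{enumerate}
\item the action $\rho_h$ is amenable;
\item if $\Gamma_1$ has a dense orbit, then $\rho_h$ is minimal.
\end{enumerate}
If $\Gamma_1$ and $\Gamma_2$ are finite, then $\mathcal V$ can be taken open.}

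\medskip

For example, taking isometries of orders $2$ and $3$, we obtain amenable actions of ${\rm PSL}(2,\Z)$ on spheres of every dimension. Some assumption on fixed points is needed in Theorem~B, and the $C^0$ topology is essential in Theorem~A, cf. Section~2. The answer to the second problem is the following.

\medskip

\noindent {\bf Corollary C}. {\sl For every $r\geq2$, every closed connected smooth manifold $M$ of positive dimension carries a minimal, amenable and topologically free action of $\F_r$ by homeomorphisms. The crossed product $C(M)\rtimes\F_r$ is then a Kirchberg algebra satisfying the UCT.}

\medskip

We do not know whether the actions in Corollary~C can be taken smooth, and we do not treat manifolds without a smooth structure.

Here is the idea of the proofs. After a $C^0$-small perturbation, each generator $f$ has the following property: every point $x$ is close to a polyhedron of some codimension $i$ attached to $f$, while $f(x)$ is close to a polyhedron of codimension $n-i$ attached to $f^{-1}$. Along an orbit, each edge of the Cayley tree thus receives two integers, one at each end, with sum $n$. If the polyhedra attached to the generators and to their inverses are in general position, the integers around a vertex add up to at most $n$. After division by $n$, these are exactly the relations satisfied by the masses which a probability measure on the compactified tree gives to its half-trees. We obtain an equivariant family of such measures, and amenability follows.

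Several ingredients are borrowed. Pushing a map towards the skeleta of a fine triangulation is the method by which Shub, following Smale, proved the $C^0$-density of structural stability \cite{Shub}, \cite{SS}; see \cite{PP} for its use with generic homeomorphisms. Putting a set in general position with its own translates is familiar from the work of Lindenstrauss \cite{Lind}. Averaging along geodesics is the standard proof of boundary amenability for trees \cite[Chapter~5]{BO}. What we add is the conversion of codimensions into measures on the tree.

Section~2 fixes the terminology. In Section~3 the three results are deduced from a criterion for amenability (Proposition~\ref{criterion}) and from two perturbation lemmas. The criterion is proved in Section~4 and the perturbations are constructed in Section~5.

\section{General set up}

We first collect some standard facts about amenable actions.

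\begin{lemma}\label{basic}
Let $G$ be a countable group.
\begin{enumerate}
\item The amenable actions form a $G_\delta$ subset of the space of actions of $G$ on $M$.
\item If $G$ acts amenably, so does every subgroup $H$. If moreover $H$ preserves a probability measure on $M$, then $H$ is an amenable group.
\item Let $G$ act on $M$ and let $\theta:\pi\to G$ be a homomorphism. If the resulting action of $\pi$ is amenable, then $\theta(\pi)$ acts amenably.
\item Let $G$ act on $M$. If a normal subgroup $H$ acts amenably and $G/H$ is amenable, then $G$ acts amenably.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A continuous map $m$ is uniformly continuous, so inequality~(\ref{amenable}) persists, with the same $m$, for nearby actions.

(2) Push $m_x$ forward by an $H$-equivariant map $G\to H$. If $H$ preserves a probability measure, integrating the resulting map against it gives almost invariant elements of $\Prob(H)$.

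(3) Push $m_x$ forward by $\theta$.

(4) Let $A\subset G$ be finite, let $\varepsilon>0$, and let $\sigma:G/H\to G$ be a section. Choose a finite set $\Phi\subset G/H$ with $|g\Phi\,\triangle\,\Phi|<\varepsilon|\Phi|$ for all $g\in A$. Then choose $m:M\to\Prob(H)$ satisfying~(\ref{amenable}) for the elements $\sigma(gq)^{-1}g\sigma(q)$ of $H$, where $g\in A$ and $q\in\Phi$. The map
$$
x\longmapsto\frac1{|\Phi|}\sum_{q\in\Phi}\sigma(q)\cdot m_{\sigma(q)^{-1}x}
$$
satisfies~(\ref{amenable}) for $A$ and $2\varepsilon$.
\end{proof}

The polyhedra mentioned in the Introduction will be organized in flags. Upper indices stand for codimensions.

\begin{definition}\label{flags}
A {\it flag}\, $P$ is a sequence of compact sets
$$
M=P^0\supset P^1\supset\cdots\supset P^n .
$$
It is {\it smooth}\, if each $P^i$ is a finite union of smoothly embedded open discs of codimension at least $i$. In this case $P^1$ is nowhere dense and $P^n$ is finite. Flags $P_1,\dots,P_k$ are in {\it general position}\, if
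$$
P_1^{i_1}\cap\cdots\cap P_k^{i_k}=\emptyset\qquad\text{whenever }\ i_1+\cdots+i_k>n .
$$
\end{definition}

\begin{definition}\label{adapted}
Let $P,Q$ be flags and let $\eta>0$. A homeomorphism $f$ is {\it $\eta$-adapted}\, to $(P,Q)$ if for every $x\in M$ there is $i\in\{0,\dots,n\}$ such that
$$
d(x,P^i)<\eta\qquad\text{and}\qquad d(f(x),Q^{n-i})<\eta .
$$
A sequence of homeomorphisms $(f_N)$ {\it collapses onto}\, $(P,Q)$ if, for every sequence $(x_N)$ in $M$, all accumulation points of $(x_N,f_N(x_N))$ belong to $\bigcup_{i=0}^nP^i\times Q^{n-i}$.
\end{definition}

The following facts come directly from the definitions and from the compactness of $M$. They will be used without further mention.
\begin{itemize}
\item Being $\eta$-adapted to $(P,Q)$ is an open condition on $f$. It holds if and only if $f^{-1}$ is $\eta$-adapted to $(Q,P)$.
\item If $(f_N)$ collapses onto $(P,Q)$ and $\eta>0$, then $f_N$ is $\eta$-adapted to $(P,Q)$ for all large $N$.
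\item If $(f_N)$ collapses onto $(P,Q)$ and $u,v\in\Homeo$, then $(vf_Nu^{-1})$ collapses onto $(u(P),v(Q))$.
\item General position persists when each flag is moved by a homeomorphism close enough to the identity.
\end{itemize}

In order to treat Theorems~A and~B together, we let fundamental groups of graphs act. Let $\graph$ be a finite connected graph with a base vertex; loops are allowed. Each edge is taken with both orientations, and $\bar e$ denotes the reverse of the oriented edge $e$. A {\it labelling}\, of $\graph$ assigns to every oriented edge $e$ a homeomorphism $f_e$, with $f_{\bar e}=f_e^{-1}$. Paths are written from right to left, like compositions. For a path $c=e_k\cdots e_1$ we set $f_c=f_{e_k}\circ\cdots\circ f_{e_1}$. Then $g\mapsto f_g$ is an action of $\pi_1(\graph)$ on $M$.

We end this section with three remarks on the scope of the statements and of the method. They are not used later.

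\begin{remark}
The assumption on fixed points cannot be dropped from Theorem~B. Let $\Gamma_1,\Gamma_2$ be infinite cyclic groups of diffeomorphisms of the $2$-torus. Suppose that each of them fixes a circle pointwise, and that these two circles have non-zero intersection number. For every $h$ isotopic to the identity, $\rho_h$ has a global fixed point, so it is not amenable.
\end{remark}

\begin{remark}
For large $r$, Theorem~A has no analogue in the $C^k$ topology, $1\leq k\leq\infty$. Take concentric coordinate balls $B\subset B'$, with $B$ open and $B'$ closed. Let $f_1,\dots,f_{r-1}$ be diffeomorphisms mapping $B'$ into its interior, with derivatives of norm less than $1$ on $B'$, and such that the sets $f_j(B)$ cover $\overline B$. Let $f_r$ have a hyperbolic fixed point in $B$. These conditions are $C^1$-open. Every point of $B$ lies in $w(B')$ for arbitrarily long positive words $w$ in $f_1,\dots,f_{r-1}$, so the fixed points of these words are dense in $B$. A $C^k$-small conjugation of $f_r$ therefore produces a non-cyclic stabilizer.
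\end{remark}

\begin{remark}
A Schottky configuration consists of pairwise disjoint compact sets $A_1,B_1,A_2,B_2$ such that $f_j(M\setminus A_j)\subset B_j$. Such configurations would not suffice for Theorem~A, since there is none on the complex projective plane. Indeed, by duality, every neighborhood of $A_j\cup B_j$ would carry a non-zero class of $H_2(M;\mathbb Q)$, and any two such classes intersect. This is why our flags are allowed to meet one another.
\end{remark}

\section{Proofs of Theorems A and B and of Corollary C}

The proofs rest on the following criterion, which is established in Section~4.

\begin{proposition}\label{criterion}
Let $\graph$ be a finite connected graph with a flag $P_e$ attached to each oriented edge $e$. Assume that, at every vertex, the flags of the outgoing edges are in general position. Then there is $\eta>0$ with the following property: if $(f_e)$ is a labelling such that each $f_e$ is $\eta$-adapted to $(P_e,P_{\bar e})$, then $\pi_1(\graph)$ acts amenably on $M$.
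\end{proposition}

Its hypotheses will be achieved by means of two lemmas, which are proved in Section~5.

\begin{lemma}\label{collapse}
{\rm (a)} Let $\mathcal W\subset\Homeo$ be a non-empty open set. There are smooth flags $P,Q$, a sequence $(f_N)$ collapsing onto $(P,Q)$ and a neighborhood $\mathcal O$ of the identity in $\Homeo$ such that $vf_Nu^{-1}\in\mathcal W$ for all $N$ and all $u,v\in\mathcal O$.

{\rm (b)} Some sequence of diffeomorphisms of $M$ collapses onto a pair of smooth flags.
\end{lemma}

\begin{lemma}\label{position}
{\rm (a)} Given smooth flags $P_1,\dots,P_k$, there are diffeomorphisms $u_1,\dots,u_k$ arbitrarily close to the identity such that $u_1(P_1),\dots,u_k(P_k)$ are in general position.

{\rm (b)} Let $P$ be a smooth flag and let $E$ be a finite set of diffeomorphisms, any two of which agree at only finitely many points. There is a diffeomorphism $u$ arbitrarily close to the identity such that the flags $\gamma^{-1}u(P)$, $\gamma\in E$, are in general position.
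\end{lemma}

\begin{proof}[Proof of Theorem A]
Let $\mathcal U$ be the interior of the set of amenable actions of $\F_r$. Item~(1) holds by definition. Item~(2) follows from Lemma~\ref{basic}(2), since amenable subgroups of a free group are trivial or cyclic.

To prove that $\mathcal U$ is dense, take non-empty open sets $\mathcal W_1,\dots,\mathcal W_r$ in $\Homeo$. Apply Lemma~\ref{collapse}(a) to each of them, and then Lemma~\ref{position}(a) to the $2r$ resulting flags. We obtain flags $P_1,Q_1,\dots,P_r,Q_r$ in general position and, for each $j$, a sequence $(f_{j,N})_N$ in $\mathcal W_j$ collapsing onto $(P_j,Q_j)$.

Let $\graph$ have one vertex and $r$ loops $e_1,\dots,e_r$. Attach $P_j$ to $e_j$ and $Q_j$ to $\bar e_j$, and let $\eta$ be given by Proposition~\ref{criterion}. The tuples whose $j$-th entry is $\eta$-adapted to $(P_j,Q_j)$ for every $j$ form an open set of amenable actions. This set contains $(f_{1,N},\dots,f_{r,N})$ for large $N$. Hence $\mathcal U$ meets $\mathcal W_1\times\cdots\times\mathcal W_r$.

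The same argument, started from Lemma~\ref{collapse}(b), produces a tuple of diffeomorphisms in $\mathcal U$.
\end{proof}

Minimality will come from the next observation.

\begin{lemma}\label{meets}
Let $\Gamma_1,\Gamma_2$ be subgroups of $\Homeo$, let $P,Q$ be flags and let $U\subset M$ be open. Suppose that:
\begin{itemize}
\item[(i)] $\bigcap_{\gamma\in E}\gamma^{-1}(P^1)=\emptyset$ for some finite set $E\subset\Gamma_1$;
\item[(ii)] $\beta(Q^n)\cap Q^1=\emptyset$ for some $\beta\in\Gamma_2$;
\item[(iii)] $P^n\subset\Gamma_1U$.
\end{itemize}
If $\eta$ is small enough and $h$ is $\eta$-adapted to $(P,Q)$, then every orbit of $\rho_h$ meets $U$.
\end{lemma}

\begin{proof}
By compactness, the following statements hold for small $\eta$. For every $x\in M$ there is $\gamma\in E$ with $d(\gamma x,P^1)\geq\eta$. If $d(z,Q^n)<\eta$, then $d(\beta z,Q^1)\geq\eta$. The $\eta$-neighborhood of $P^n$ is contained in $\Gamma_1U$.

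Take $x\in M$ and choose $\gamma$ as above. At the point $\gamma x$, the index in Definition~\ref{adapted} can only be $i=0$. Thus $d(h\gamma x,Q^n)<\eta$, and so $d(\beta h\gamma x,Q^1)\geq\eta$. At the point $y=h^{-1}\beta h\gamma x$, the index can therefore only be $i=n$. Hence $d(y,P^n)<\eta$ and $y\in\Gamma_1U$. Since $y$ lies in the orbit of $x$, this orbit meets $U$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Put $G=\Gamma_1\ast\Gamma_2$ and let $H$ be the kernel of the natural map $G\to\Gamma_1\times\Gamma_2$. It is generated by the commutators $\beta^{-1}\gamma^{-1}\beta\gamma$, where $\gamma\in\Gamma_1$ and $\beta\in\Gamma_2$, cf. \cite[I.1.3]{Serre}. Given finite sets $E_1\subset\Gamma_1$ and $E_2\subset\Gamma_2$ containing the identity, let $H(E_1,E_2)$ be the subgroup generated by the commutators with $\gamma\in E_1$ and $\beta\in E_2$. Let $\mathcal V(E_1,E_2)$ be the interior of the set of those $h$ for which $H(E_1,E_2)$ acts amenably through $\rho_h$.

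We claim that $\mathcal V(E_1,E_2)$ is dense. Let $\mathcal W\subset\Homeo$ be open and non-empty. Apply Lemma~\ref{collapse}(a), and then Lemma~\ref{position}(b) to each of the two flags. This gives a sequence $(h_N)$ collapsing onto a pair $(P,Q)$ of smooth flags, such that:
\begin{itemize}
\item[(P1)] the flags $\gamma^{-1}(P)$, $\gamma\in E_1$, are in general position, and so are the flags $\beta^{-1}(Q)$, $\beta\in E_2$;
\item[(P2)] $h_Nu^{-1}\in\mathcal W$ for all $N$ and all $u$ in a fixed neighborhood of the identity.
\end{itemize}

Let $\graph$ be the complete bipartite graph with vertices $[\beta]$, $\beta\in E_2$, and $\langle\gamma\rangle$, $\gamma\in E_1$, based at $[1]$. For the edge $e$ going from $[\beta]$ to $\langle\gamma\rangle$, set
$$
P_e=\gamma^{-1}(P),\qquad P_{\bar e}=\beta^{-1}(Q),\qquad f_e=\beta^{-1}h\gamma .
$$
By (P1), the outgoing flags are in general position at every vertex. The sequence $(\beta^{-1}h_N\gamma)$ collapses onto $(P_e,P_{\bar e})$. So, for large $N$, Proposition~\ref{criterion} shows that $\pi_1(\graph)$ acts amenably for all $h$ in a neighborhood of $h_N$.

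Assigning the element $\beta^{-1}\gamma$ of $G$ to the edge $e$ defines a homomorphism $\theta:\pi_1(\graph)\to G$. The path $[\beta]\to\langle\gamma\rangle\to[\beta']$ carries the element $\gamma^{-1}\beta'\beta^{-1}\gamma$ and the homeomorphism
$$
\gamma^{-1}h^{-1}\beta'\beta^{-1}h\gamma=\rho_h(\gamma^{-1}\beta'\beta^{-1}\gamma).
$$
Every loop at $[1]$ is a product of such paths, so the action of $\pi_1(\graph)$ is $\rho_h\circ\theta$. Moreover $\theta$ sends the loop
$$
[1]\to\langle\gamma\rangle\to[\beta]\to\langle1\rangle\to[1]
$$
to $\beta^{-1}\gamma^{-1}\beta\gamma$, so its image contains $H(E_1,E_2)$. By items (2) and (3) of Lemma~\ref{basic}, we have $h_N\in\mathcal V(E_1,E_2)\cap\mathcal W$ for large $N$. This proves the claim.

Suppose that $h$ belongs to all of the countably many open dense sets $\mathcal V(E_1,E_2)$. Every finite subset of $H$ lies in some $H(E_1,E_2)$, so $H$ acts amenably. Since $G/H=\Gamma_1\times\Gamma_2$ is amenable, $\rho_h$ is amenable by Lemma~\ref{basic}(4). This proves item~(1). If both groups are finite, the single open set $\mathcal V(\Gamma_1,\Gamma_2)$ suffices, and item~(2) is vacuous.

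Assume now that $\Gamma_1$ has a dense orbit, so that $\Gamma_1$ is infinite. For a non-empty open set $U\subset M$, let $\mathcal M(U)$ be the set of those $h$ for which every orbit of $\rho_h$ meets $U$. For such an $h$, finitely many translates of $U$ cover $M$. Hence $\mathcal M(U)$ is open.

To see that $\mathcal M(U)$ is dense, fix $\mathcal W$ as before and take $(h_N)$, $P$, $Q$ satisfying (P1) and (P2) with $|E_1|=n+1$ and $E_2=\{1,\beta\}$, $\beta\neq1$. Then (P1) gives conditions (i) and (ii) of Lemma~\ref{meets}. The set $\Gamma_1U$ is open and dense, and $P^n$ is finite. Hence there is a diffeomorphism $u$, as close to the identity as we wish, with $u(P^n)\subset\Gamma_1U$. The flags $u(P)$ and $Q$ then satisfy (i), (ii) and (iii). Consequently $h_Nu^{-1}\in\mathcal M(U)\cap\mathcal W$ for large $N$.

We take for $\mathcal V$ the intersection of all the sets $\mathcal V(E_1,E_2)$ and $\mathcal M(U)$, where $U$ runs through a countable basis of $M$.
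\end{proof}

To derive Corollary~C we must find a generator with a dense orbit, and we do so by letting this generator vary as well. Suppose that $n\geq2$. Let $\mathcal X$ be the closure in $\Homeo$ of the group of diffeomorphisms preserving the Riemannian measure. Let $\mathcal X_0$ consist of those measure preserving diffeomorphisms which have finitely many periodic points of each period. By the conservative Kupka-Smale theorem \cite{Rob}, whose proof is local and does not use orientability, $\mathcal X_0$ is dense in $\mathcal X$. The next lemma is proved by an argument of Oxtoby \cite{Oxtoby}.

\begin{lemma}\label{transitive}
The elements having a dense orbit are dense in $\mathcal X$.
\end{lemma}

\begin{proof}
Let $U,V\subset M$ be non-empty open sets. The set of those $a\in\mathcal X$ which have an orbit meeting both $U$ and $V$ is open. By the Baire theorem it suffices to show that it is dense.

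Fix $a\in\mathcal X_0$ and $\delta>0$. Choose a shortest chain of overlapping open balls $B_1,\dots,B_m$ of diameter less than $\delta$ such that $B_1$ meets $U$ and $B_m$ meets $V$. Balls with non-consecutive indices are then disjoint. Put $W_0=U\cap B_1$, $W_m=B_m\cap V$ and $W_i=B_i\cap B_{i+1}$ for $0<i<m$. By Poincar\'e recurrence, there are non-periodic points $z_i\in W_i$ lying on distinct orbits, and integers $k_i\geq1$, such that $z_i'=a^{k_i}(z_i)$ belongs to $W_i$. Let $Z$ be the finite set of all the points $a^j(z_i)$ with $0\leq j\leq k_i$.

Since $n\geq2$, a ball minus a finite set is connected. So, for $1\leq i\leq m$, some measure preserving diffeomorphism $u_i$ supported in $B_i$ sends $z'_{i-1}$ to $z_i$ and fixes $Z\setminus\{z'_{i-1},z_i\}$ pointwise. Let $u$ be the composition of the $u_i$ of even index, followed by those of odd index. It moves points by at most $2\delta$, and the orbit of $z_0$ under $ua$ passes through $z_1,\dots,z_m$.
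\end{proof}

\begin{proof}[Proof of Corollary C]
We first find a minimal amenable action of $\F_2$. If $n=1$, apply Theorem~B to two groups generated by irrational rotations.

Let $n\geq2$ and fix $b\in\mathcal X_0$. To each point $(a,h)$ of the Baire space $\mathcal X\times\Homeo$ associate the action of $\F_2$ generated by $a$ and $h^{-1}bh$. The pairs giving an amenable action form a $G_\delta$ set, by Lemma~\ref{basic}(1). This set is dense, because Theorem~B applies to the infinite cyclic groups generated by $a$ and $b$ whenever $a\in\mathcal X_0$.

For a non-empty open set $U\subset M$, the pairs for which every orbit meets $U$ form an open set. It remains to check that this set is dense. Fix $a_0\in\mathcal X_0$ and a non-empty open set $\mathcal W\subset\Homeo$. Take $(h_N)$, $P$, $Q$ satisfying (P1) and (P2) for $E_1=\{1,a_0,\dots,a_0^n\}$ and $E_2=\{1,b\}$. By Lemma~\ref{transitive}, we can choose $a\in\mathcal X$ with a dense orbit and arbitrarily close to $a_0$. In particular, we may assume that $\bigcap_{j=0}^na^{-j}(P^1)=\emptyset$. Next choose $u$ close to the identity such that $u(P^n)\subset\bigcup_{j\in\Z}a^j(U)$. Lemma~\ref{meets} applies to the flags $u(P)$ and $Q$. It shows that $(a,h_Nu^{-1})$ has the required property for large $N$, and $h_Nu^{-1}\in\mathcal W$. By the Baire theorem, a generic pair $(a,h)$ gives a minimal amenable action of $\F_2$.

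The group $\F_r$ is the kernel of a surjection $\F_2\to\Z/(r-1)\Z$, and it acts amenably by Lemma~\ref{basic}(2). The $\F_2$-translates of a minimal set of $\F_r$ partition $M$ into finitely many closed sets. As $M$ is connected, $\F_r$ acts minimally.

Suppose that some $g\neq1$ in $\F_r$ fixes a non-empty open set $U$ pointwise. Let $C$ be the maximal cyclic subgroup containing $g$. If $kU$ meets $U$, then $g$ and $kgk^{-1}$ have a common fixed point. They generate a cyclic group by Lemma~\ref{basic}(2), and this forces $k\in C$. Therefore the open sets $kCU$, for $kC\in\F_r/C$, are pairwise disjoint. By minimality they cover $M$, which contradicts connectedness. So the action is topologically free. The last assertion is the theorem of \cite{GGKN} recalled in the Introduction.
\end{proof}

\section{Proof of Proposition~\ref{criterion}}

The proof has three steps. We turn codimensions into continuous weights, we read the weights as a measure on a compactified tree, and we average along geodesics.

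Since there are finitely many flags, all made of compact sets, we can fix $\eta>0$ with the following property. Suppose that an index $i_e$ is given for each edge $e$ leaving a vertex $v$, and that some point is at distance less than $2\eta$ from all the sets $P_e^{i_e}$. Then $\sum_e i_e\leq n$. From now on, $(f_e)$ is a labelling such that each $f_e$ is $\eta$-adapted to $(P_e,P_{\bar e})$.

\begin{lemma}\label{weights}
There are continuous functions $\varphi_e:M\to[0,1]$ such that
\begin{equation}\label{relations}
\sum_{e\ {\rm leaving}\ v}\varphi_e\leq1
\qquad\text{and}\qquad
\varphi_e+\varphi_{\bar e}\circ f_e=1
\end{equation}
for every vertex $v$ and every oriented edge $e$.
\end{lemma}

\begin{proof}
Let $\chi:[0,\infty]\to[0,1]$ be continuous, equal to $1$ on $[0,\eta]$ and to $0$ on $[2\eta,\infty]$. Set
$$
\psi_e(x)=\frac1n\,\max_{0\leq i\leq n}\ i\,\chi\big(d(x,P_e^i)\big).
$$
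The number $n\psi_e(x)$ is at most the largest $i$ for which $d(x,P^i_e)<2\eta$. By the choice of $\eta$, the functions $\psi_e$ satisfy the first relation in~(\ref{relations}).

For every $x$ there is an index $i$ with $d(x,P_e^i)<\eta$ and $d(f_e(x),P_{\bar e}^{n-i})<\eta$. Hence
$$
\psi_e(x)+\psi_{\bar e}(f_e(x))\geq\frac in+\frac{n-i}n=1 .
$$
Choose one orientation $e$ of each edge, and put $\varphi_e=\psi_e$ and $\varphi_{\bar e}=1-\psi_e\circ f_e^{-1}$. The second relation in~(\ref{relations}) holds by construction. The first one still holds because $0\leq\varphi_{\bar e}\leq\psi_{\bar e}$.
\end{proof}

Let $T$ be the universal covering tree of $\graph$. Its vertices are the reduced paths $c$ starting at the base vertex, and we denote the trivial path by $o$. Its oriented edges are the pairs $a=(c,e)$, where $e$ leaves the endpoint of $c$. Such an edge goes from $c$ to the reduction of $ec$. The group $\pi=\pi_1(\graph)$ acts freely on $T$ by $g\cdot c=cg^{-1}$.

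Let $\overline T$ be the compact space formed by the vertices and the ends of $T$. For an oriented edge $a$, the {\it half-tree}\, $T_a\subset\overline T$ consists of the vertices and ends lying on the side towards which $a$ points. For $x\in M$ and $a=(c,e)$, put
$$
w_x(a)=\varphi_e(f_c(x)).
$$

\begin{lemma}\label{measure}
For every $x\in M$ there is a unique probability measure $\nu_x$ on $\overline T$ such that $\nu_x(T_a)=w_x(a)$ for all oriented edges $a$. Moreover $\nu_{gx}=g_*\nu_x$ for all $g\in\pi$.
\end{lemma}

\begin{proof}
By~(\ref{relations}), we have $w_x(a)+w_x(\bar a)=1$ for every edge $a$, and the number
$$
q_x(c)=1-\sum_{a\ {\rm leaving}\ c}w_x(a)
$$
is non-negative for every vertex $c$. If $a$ ends at $c$, it follows that
\begin{equation}\label{additive}
w_x(a)=q_x(c)+\sum_{a'\ {\rm leaving}\ c,\ a'\neq\bar a}w_x(a').
\end{equation}

For $k\geq1$, let $\mathcal P_k$ be the finite partition of $\overline T$ whose elements are the singletons $\{c\}$, with $c$ at distance less than $k$ from $o$, and the half-trees $T_a$, with $a$ going from distance $k-1$ to distance $k$. Give these sets the masses $q_x(c)$ and $w_x(a)$, respectively. The total mass of $\mathcal P_1$ is $1$ by the definition of $q_x(o)$. By~(\ref{additive}), the masses on $\mathcal P_{k+1}$ refine those on $\mathcal P_k$. Since $\overline T$ is the inverse limit of these partitions, the masses define a probability measure $\nu_x$.

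We have $\nu_x(T_a)=w_x(a)$ when $a$ points away from $o$. Taking complements gives the same equality for the other edges. The masses of the half-trees determine those of the vertices, so $\nu_x$ is unique. Finally, $f_{cg^{-1}}(gx)=f_c(x)$ shows that $w_{gx}(g\cdot a)=w_x(a)$, and equivariance follows from uniqueness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion}]
Fix an integer $L\geq1$. Given a vertex $c$ and a point $\xi\in\overline T$, let $c=c_0,c_1,c_2,\dots$ be the geodesic from $c$ to $\xi$. If $\xi$ is a vertex, the sequence is continued by repeating $\xi$. Put
$$
\lambda_{c,\xi}=\frac1L\sum_{j=0}^{L-1}\delta_{c_j}.
$$
If $c$ and $c'$ are adjacent, one of the two corresponding sequences is the shift of the other. So, for arbitrary vertices $c$ and $c'$,
$$
\Vert\lambda_{c,\xi}-\lambda_{c',\xi}\Vert_1\leq\frac{2\,{\rm dist}(c,c')}L .
$$

Define a probability measure on the vertices of $T$ by
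$$
\mu_x=\int_{\overline T}\lambda_{o,\xi}\,d\nu_x(\xi).
$$
The integrand is constant on each element of $\mathcal P_L$, and the masses of these elements depend continuously on $x$. Hence $x\mapsto\mu_x$ is continuous for the $\ell^1$ norm. By Lemma~\ref{measure}, we have $g\cdot\mu_x=\int\lambda_{g\cdot o,\xi}\,d\nu_{gx}(\xi)$, and therefore
$$
\Vert g\cdot\mu_x-\mu_{gx}\Vert_1\leq\frac{2\,{\rm dist}(o,g\cdot o)}L\qquad(g\in\pi,\ x\in M).
$$
As $\pi$ acts freely on the set of vertices, there is an equivariant map from this set to $\pi$. Let $m_x\in\Prob(\pi)$ be the image of $\mu_x$. It satisfies the same estimate, which gives~(\ref{amenable}) for large $L$.
\end{proof}

\section{Constructing the perturbations: proofs of Lemmas~\ref{collapse} and~\ref{position}}

The homeomorphisms to be perturbed need not be limits of diffeomorphisms. To deal with them we use the following classical taming theorem.

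\begin{theorem}\label{taming}
Let $M$ be a closed PL manifold of dimension $n$, let $X\subset M$ be a compact subpolyhedron of dimension $k$ with $2k<n$, and let $f\in\Homeo$. There are homeomorphisms $u$ arbitrarily close to the identity such that $uf|_X$ is piecewise linear.
\end{theorem}

For $n\leq3$, this holds because $f$ itself is a limit of PL homeomorphisms \cite{Moise}. For $n=4$ we have $2k+2\leq n$, and Gluck \cite{Gluck} proved the conclusion for all locally tame embeddings of $X$ in this range. For $n\geq5$ we have $k\leq n-3$. In this range the conclusion holds for all locally $1$-co-connected embeddings of $X$, by results of Bryant and Seebeck \cite{BS}, \cite{Bryant}; see also \cite[Chapter~5]{DV}. The embedding $f|_X$ satisfies these local hypotheses, since it is piecewise linear for the PL structure transported by $f$.

\begin{lemma}\label{disjoint}
Let $X,Y$ be compact subpolyhedra of a closed PL manifold $M$, with $\dim X+\dim Y<n$. The homeomorphisms $f$ such that $f(X)\cap Y=\emptyset$ form an open and dense subset of $\Homeo$.
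\end{lemma}

\begin{proof}
Openness is clear. Exchanging $X$ with $Y$ and $f$ with $f^{-1}$ if necessary, we may assume that $2\dim X<n$. By Theorem~\ref{taming}, a small perturbation of $f$ makes $f(X)$ a subpolyhedron. By PL general position, a small ambient isotopy then moves it off $Y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{collapse}]
(a) Fix $f\in\mathcal W$ and let $\omega$ be its modulus of continuity. Choose $\delta>0$ such that $\mathcal W$ contains every homeomorphism at uniform distance at most $3\delta+\omega(2\delta)$ from $f$. Let $\mathcal O$ be the set of homeomorphisms which move all points by less than $\delta$.

Take a smooth triangulation of $M$ whose simplices have diameter less than $\delta$. Denote by $t_p(x)$ the barycentric coordinate of $x$ at the vertex $p$. Let $Q^j$ be the $(n-j)$-skeleton. Let $P^i$ be the set of points $x$ for which $\max_pt_p(x)$ is attained by at least $i+1$ vertices. This is a subcomplex of dimension $n-i$ of the barycentric subdivision, namely the $(n-i)$-skeleton of the dual cell decomposition. Both $P$ and $Q$ are smooth flags.

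Define $\alpha_N:M\to M$ by
$$
t_p(\alpha_N(x))=\frac{t_p(x)^N}{\sum_{p'}t_{p'}(x)^N}.
$$
This map preserves every simplex. It is a homeomorphism, whose inverse is given by the same formula with exponent $1/N$.

The sequence $(\alpha_N)$ collapses onto $(P,Q)$. Indeed, suppose that $(x_N,\alpha_N(x_N))\to(x,y)$ along a subsequence. The vertices $p$ at which $t_p(x)$ is maximal span a simplex $\sigma$, say of dimension $i$, and so $x\in P^i$. If $p$ is not a vertex of $\sigma$, the ratio $t_p(x_N)/\max_{p'}t_{p'}(x_N)$ converges to a number less than $1$. Hence $t_p(y)=0$. This shows that $y\in\sigma\subset Q^{n-i}$.

If $j>i$, then $\dim Q^{n-i}+\dim P^j=i+n-j<n$. By Lemma~\ref{disjoint}, there is a homeomorphism $g$ at distance less than $\delta$ from $f$ such that
\begin{equation}\label{separated}
g(Q^{n-i})\cap P^j=\emptyset\qquad\text{whenever }\ j>i .
\end{equation}
Set $f_N=\alpha_N\,g\,\alpha_N$. For $u,v\in\mathcal O$, the maps $\alpha_Nu^{-1}$ and $v\alpha_N$ move points by at most $2\delta$. So $vf_Nu^{-1}$ is at distance at most $3\delta+\omega(2\delta)$ from $f$, and it belongs to $\mathcal W$.

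It remains to see that $(f_N)$ collapses onto $(P,Q)$. Suppose that $(x_N,f_N(x_N))\to(x,z)$ along a subsequence. Passing to a further subsequence, we may assume that $\alpha_N(x_N)\to y$. Since $(\alpha_N)$ collapses onto $(P,Q)$, there are indices $i,j$ such that
$$
(x,y)\in P^i\times Q^{n-i}\qquad\text{and}\qquad(g(y),z)\in P^j\times Q^{n-j}.
$$
The point $g(y)$ lies in $g(Q^{n-i})\cap P^j$, so $j\leq i$ by~(\ref{separated}). Therefore $z\in Q^{n-j}\subset Q^{n-i}$, and $(x,z)\in P^i\times Q^{n-i}$ as required.

(b) Let $(\phi^t)$ be the descending gradient flow of a Morse function, for a metric making the flow Morse-Smale. Put
$$
P^i=\bigcup_{{\rm ind}\,p\,\geq\,i}W^s(p),\qquad Q^j=\bigcup_{{\rm ind}\,p\,\leq\,n-j}W^u(p),
$$
where $p$ runs through the critical points. The manifolds $W^s(p)$ and $W^u(p)$ are embedded open discs of codimensions ${\rm ind}\,p$ and $n-{\rm ind}\,p$, respectively. Limits of orbit segments are broken trajectories, and the index decreases from each critical point of a broken trajectory to the next, cf. \cite[Chapter~3]{AD}. It follows that the sets $P^i$ and $Q^j$ are closed, so $P$ and $Q$ are smooth flags.

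Suppose that $(x_N,\phi^N(x_N))\to(x,y)$ along a subsequence, with $x\in W^s(p)$ and $y\in W^u(p')$. Then either $p=p'$ or a broken trajectory leads from $p$ to $p'$. In both cases ${\rm ind}\,p'\leq{\rm ind}\,p$, so that $(x,y)\in P^i\times Q^{n-i}$ with $i={\rm ind}\,p$. Thus $(\phi^N)$ collapses onto $(P,Q)$.
\end{proof}

Only Lemma~\ref{position} is left. In its second part, one diffeomorphism has to move several flags independently. This is possible because, away from a finite set, the points $\gamma x$, $\gamma\in E$, are pairwise distinct.

\begin{proof}[Proof of Lemma~\ref{position}]
We start with (b). Let $Z$ be the finite set of points at which two distinct elements of $E$ agree. As $P^1$ is closed and nowhere dense, after moving $P$ by a small diffeomorphism we may assume that $P^1$ is disjoint from $\bigcup_{\gamma\in E}\gamma(Z)$. Choose an open neighborhood $\Omega$ of $\bigcup_{\gamma\in E}\gamma^{-1}(P^1)$ whose closure is disjoint from $Z$.

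For $x\in\overline\Omega$ the points $\gamma x$ are pairwise distinct, so a vector field can take arbitrary values at them. By compactness, there is a finite-dimensional space $V$ of smooth vector fields on $M$ such that the evaluation map
$$
V\longrightarrow\bigoplus_{\gamma\in E}T_{\gamma x}M
$$
is onto for every $x\in\overline\Omega$. For $\xi\in V$, let $u_\xi$ be the time-one map of $\xi$. If $V_0$ is a small enough ball about $0$ in $V$, then
$$
\Psi:V_0\times\Omega\longrightarrow M^E,\qquad\Psi(\xi,x)=\big(u_\xi^{-1}(\gamma x)\big)_{\gamma\in E},
$$
is a submersion, and $\gamma^{-1}u_\xi(P^1)\subset\Omega$ for all $\gamma\in E$ and $\xi\in V_0$.

Consider indices $(i_\gamma)$ with $\sum_\gamma i_\gamma>n$. The set $\prod_\gamma P^{i_\gamma}$ is a finite union of submanifolds of $M^E$ of codimension greater than $n=\dim\Omega$. By parametric transversality, for almost every $\xi\in V_0$ the image of $\Psi(\xi,\cdot)$ avoids all these sets. For such a $\xi$, the intersection $\bigcap_\gamma\gamma^{-1}u_\xi(P^{i_\gamma})$ does not meet $\Omega$. But this intersection is contained in $\Omega$, because some $i_\gamma$ is positive. It is therefore empty, which proves (b).

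For (a), choose a finite-dimensional space $V$ of vector fields spanning every tangent space of $M$. The map
$$
(\xi_1,\dots,\xi_k,x)\longmapsto\big(u_{\xi_1}^{-1}(x),\dots,u_{\xi_k}^{-1}(x)\big)
$$
is a submersion from $V_0^k\times M$ to $M^k$ if $V_0$ is small. The same transversality argument shows that the flags $u_{\xi_j}(P_j)$ are in general position for almost every $(\xi_1,\dots,\xi_k)\in V_0^k$.
\end{proof}

\end{document}
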